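\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\MM}{\mathcal M}
\newcommand{\EE}{\mathcal E}
\newcommand{\kb}{\bar k}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Ql}{\overline{\Q}_\ell}
\newcommand{\git}{/\!/}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}

\title{Reduction of fundamental lemmas to codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

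\begin{document}
\maketitle

This paper gives a general criterion for the equality of two families of orbital integrals over local fields. Kazhdan and Polishchuk \cite{KP}, looking for such equalities in the framework of algebraic integration \cite{Ka}, found that Kottwitz's stabilization and Waldspurger's theorem on the Fourier transform are not peculiar to the adjoint representation. Both extend to a large class of representations with connected reductive generic stabilizer. We show that the fundamental lemma is also a general phenomenon, at least when the generic stabilizer is commutative: \emph{an identity between orbital integrals of unit functions holds everywhere as soon as it holds in codimension one on the space of invariants.}

Let $G$ be a connected reductive group over $\Q$, let $X$ be a smooth irreducible affine $G$-variety, and let $\pi:X\to B=X\git G$ be the quotient. Put $r=\dim B$.

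\medskip\noindent
{\bf Definition}. a) $X$ is \emph{toral} if $B$ is smooth and a general geometric fibre of $\pi$ is a single orbit whose stabilizer is a torus (possibly trivial).

\noindent
b) A closed subset $Z\subset B$ is \emph{thin} for $X$ if the orbits over $Z$ depend on at most $r-2$ parameters. This means that $\dim X_1-\max_{x\in X_1}\dim Gx\le r-2$ for every irreducible $G$-stable subvariety $X_1\subset\pi^{-1}(Z)$.
\medskip

For example, a nice representation in the sense of \cite{KP} is toral if its generic stabilizer is commutative and its invariants form a polynomial ring. If every fibre of $\pi$ contains finitely many orbits, as for Lie algebras and symmetric spaces, then ``thin'' just means ``of codimension at least two''.

Let $F$ be a nonarchimedean local field with ring of integers $\OO$. For generic $a\in B(\OO)$ we consider the orbital integral of the characteristic function of $X(\OO)$,
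$$I^\kappa_X(a)=\sum_{x\in G(\OO)\backslash X_a(\OO)}\frac{\kappa(x)\,w(x)}{\vol(G(\OO)_x)} .$$
Here $\kappa$ is a character of the Galois cohomology of the stabilizer and $w$ is an unramified weight, such as $\eta(f(x))|f(x)|^j$ for a semi-invariant $f$. Let $X'$ be a second toral variety, for a group $G'$, with a finite map $\nu:B'\to B$ and with isogenous generic stabilizers. By a fundamental lemma we mean an identity
$$I^\kappa_X(\nu(a'))=I^1_{X'}(a'),\qquad a'\in B'(\OO).$$

Our main result, Theorem \ref{main}, says that in large residue characteristic such an identity holds for all $a'$ if it holds for those $a'$ whose reduction avoids a thin subset. The theorem has two further hypotheses on $\kappa$, which are empty when $\kappa=1$ and $B'=B$. No relation between $(G,X)$ and $(G',X')$ is assumed. By Luna's slice theorem, what remains to be checked is a computation in rank one.

As an application we prove a new fundamental lemma, an analogue for orthogonal groups of the Jacquet--Rallis fundamental lemma (Theorem \ref{orth}). Let $A$ be a skew-adjoint operator on a quadratic space over $F$, with a cyclic vector $u$. Count the self-dual $A$-stable lattices containing $u$, with the sign given by the spinor norm. Then replacing $A$ by $\sqrt\epsilon A$, where $\epsilon$ is a nonsquare unit, changes this count only by an explicit sign.

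So far fundamental lemmas have been proved one family at a time. The Lie algebra forms of the following results are all identities of the above type:
\begin{itemize}
\item the endoscopic and nonstandard fundamental lemmas of Ng\^o \cite{N1} (see also \cite{GWZ});
\item the Jacquet--Rallis fundamental lemma of Yun \cite{Y} (see also \cite{BP});
\item the fundamental lemmas for symmetric spaces of Guo \cite{Gu}, Leslie \cite{Le} and Hameister--Leslie \cite{HL}.
\end{itemize}
The geometric proofs rest on structures special to each case, such as spectral curves, regular centralizers and dimension formulas for affine Springer fibres. Ng\^o \cite{N2} has proposed to study general orbital integrals through generalized Hitchin fibrations. The geometric core of this paper is a support theorem for fibrations of this kind, valid for every toral variety (Theorem \ref{support}). We do not treat noncommutative or disconnected generic stabilizers, and we give no explicit bound on the residue characteristic.

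The overall strategy is that of \cite{N1}: products of orbital integrals are realized as traces of Frobenius, and the supports of the resulting perverse sheaves are bounded. We bound supports by the transversality argument of Migliorini and Shende \cite{MS}. Two further ingredients make this work in general. The local one is a strict form of Ng\^o's $\delta$-regularity, which we obtain by computing symplectic volumes of arcs in the Hamiltonian reduction of $T^*X$. The link between $\delta$-regularity and symplectic geometry goes back to Ng\^o and Arinkin (see \cite{MS}), and our rank computation is modelled on the proof that symplectic resolutions are semismall \cite{Kal}. The global ingredient is to spread over a curve only the stabilizer torus, and to use $X$ only near one point. Then no orbital integrals at other places have to be cancelled, which matters because they often vanish.

The paper is organized as follows. Section \ref{alg} contains the estimate for arcs. In Section \ref{loc} we state the main theorem and reduce it to positive characteristic. Section \ref{glob} contains the support theorem, the stabilization formula and the proof of the main theorem. Section \ref{orthsec} treats orthogonal groups.

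\medskip\noindent
{\it Notation}. We spread out all data over $\Z[1/n]$ for a suitable $n$, and ``large characteristic'' refers to a bound depending only on these data. The letter $k$ denotes a finite field of large characteristic $p$, and $\sigma$ its Frobenius. We fix an isomorphism $\Ql\simeq\mathbb C$, where $\ell\neq p$. A group or an automorphism written as a subscript of a module denotes coinvariants. We often use that a torus over $\kb((t))$, or over the function field of a curve over an algebraically closed field, has no higher Galois cohomology and has surjective norm maps from finite Galois extensions.

\section{Algebraic results}\label{alg}

\subsection{Toral varieties}\label{setup}

Let $X$ be toral, let $\XX=[X/G]$, and let $Z$ be thin for $X$. Choose a nonzero $\Delta\in\Q[B]$ vanishing on $Z$, and use the subscript $0$ for restriction to $B_0=\{\Delta\ne0\}$. For suitable $\Delta$, the map $X_0\to B_0$ is smooth and $\XX_0\to B_0$ is a gerbe banded by a torus $T$ over $B_0$. We may write
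$$T=\widetilde B_0\times^\Ga(\La\otimes\Gm),$$
where $\Ga$ is a finite group, $\widetilde B_0\to B_0$ is a $\Ga$-torsor and $\La$ is a $\Ga$-lattice. We always assume $p\nmid|\Ga|$. Fix $m\geq1$ such that $\Delta^m$ kills the cokernel of $d\pi:TX\to\pi^*TB$.

\subsection{The Hamiltonian reduction}

Let $\ZZ\subset T^*X$ be the closure of the image of $d\pi^*:X\times_BT^*B\to T^*X$, and let $Y=\ZZ\git G$. The covectors in $\ZZ$ vanish on the tangent spaces to the orbits. We have $\Q[B]\subset\Q[Y]\subset\Q[T^*B]$ and $Y_0=T^*B_0$. The vector bundle $T^*B$ acts by translations on $\ZZ$, and hence on $Y$.

Choose a resolution $\widetilde Y\to Y$ which is an isomorphism over $Y_0$. Let $\omega$ be the symplectic form of $T^*B_0$.

\begin{prop}\label{form}
The form $\omega$ is regular on $\widetilde Y$, and $\omega^r$ vanishes along every prime divisor of $\widetilde Y$ lying over $Z$.
\end{prop}

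\begin{proof}
We work over $\mathbb C$. Let $W$ be the normalization of the closure of $\ZZ_0$ in $\ZZ\times_Y\widetilde Y$. The projection $\ZZ\times_Y\widetilde Y\to\widetilde Y$ is a good quotient, so it maps closed invariant sets to closed sets. Hence $h:W\to\widetilde Y$ is surjective. The form $h^*\omega$ is the pull-back of the symplectic form of $T^*X$, so it is regular on the smooth locus of $W$.

Let $E\subset\widetilde Y$ be a prime divisor, and let $E'\subset W$ be a prime divisor dominating it. Near a general point of $E'$ we have $h=(w_1^e,w_2,\dots,w_{2r})$ in suitable analytic coordinates. The pull-back by such a map of a form with a pole along $E$ still has a pole. This proves the first assertion.

Suppose that $E$ lies over $Z$. Let $X_1$ be the closure of the image of $E'$ in $X$. It is irreducible and $G$-stable, and it lies over $Z$. By Rosenlicht's theorem, a dense open subset of $X_1$ has a smooth map to a smooth variety $Q$ whose fibres are the orbits. We have $\dim Q\le r-2$. If $(x,\xi)\in\ZZ$ comes from a general point of $E'$, then $\xi|_{T_xX_1}$ is the pull-back of a covector on $Q$. This gives a rational map $E'\dashrightarrow T^*Q$ compatible with the Liouville forms. Therefore $h^*\omega|_{E'}$, and hence $\omega|_E$, has rank at most $2r-4$. A nondegenerate form on a space of dimension $2r$ has rank $2r-2$ on every hyperplane. So $\omega^r$ vanishes along $E$.
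\end{proof}

\subsection{Arcs}\label{arcsec}

We now work over $k$, in an affine open subset $B^1\subset B_k$ with \'etale coordinates. Write $\mathrm{Jet}_nB^1$ for the variety of arcs modulo $t^n$, which has dimension $nr$.

Let $x\in X(\kb[[t]])$ be such that $a=\pi(x)$ is an arc in $B^1$ and $d=\val\Delta(a)$ is finite. Put
$$Q_x=\operatorname{coker}(d\pi:x^*TX\to a^*TB).$$
This module is killed by $t^{md}$. The residue pairing identifies its dual $Q_x^*$ with the set of polar parts of those covectors $\eta\in a^*T^*B[1/t]$ for which $d\pi_x^*\eta$ is integral. Using the coordinates, we view $Q_x^*$ as a subspace of the affine space $\Pi_d=(t^{-md}\kb[[t]]/\kb[[t]])^r$.

\begin{prop}\label{arcs}
There is an integer $c\ge m$, independent of $k$ and $B^1$, with the following property. For each $d\ge1$, all the pairs $(a\bmod t^{cd},\eta)$ with $\eta\in Q_x^*$ lie in a subvariety $\mathcal P_d\subset\mathrm{Jet}_{cd}B^1\times\Pi_d$ such that
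$$\dim\mathcal P_d\le cdr-1,\qquad \dim\{(a,\eta)\in\mathcal P_d: a(0)\in Z\}\le cdr-2 .$$
The same holds for any larger $c$.
\end{prop}

\begin{proof}
Define $\mathcal P_d$ by two conditions: $\val\Delta(a)=d$, and the point $(a,\eta)$ of $Y_0(\kb((t)))$ lies in $Y(\kb[[t]])$. Since $T^*B$ acts on $Y$, they depend only on the polar part of $\eta$. Suppose that the coordinate ring of $Y$ is generated by functions of degree at most $l$ in $\eta$. Then for $c\ge lm+2$ the conditions depend only on $a\bmod t^{cd}$, and they define a locally closed subvariety. If $\eta\in Q_x^*$, then $(x,d\pi_x^*\eta)$ is an integral point of $\ZZ$, so $(a,\eta)\in\mathcal P_d$.

Let $k'\supset k$ have $q$ elements. Then $q^{-cdr}\#\mathcal P_d(k')$ is the $|\omega^r|$-volume of the corresponding subset of $Y_0(k'((t)))$. Since $\widetilde Y\to Y$ is proper, this subset consists of points of $\widetilde Y(k'[[t]])$, and their reductions lie in the divisor $\Delta=0$. As $\omega$ is regular, the volume is $O(q^{-1})$.

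If $a(0)\in Z$, the reduction lies in a subset of codimension two or in a divisor along which $\omega^r$ vanishes. In that case the volume is $O(q^{-2})$. Both bounds now follow from the Lang--Weil estimates.
\end{proof}

\section{Toral varieties over local fields}\label{loc}

In this section $F$ is a nonarchimedean local field of large residue characteristic, and $q$ is the order of its residue field. We write $B(\OO)^\circ=B(\OO)\cap B_0(F)$, and use the same notation for varieties finite over $B$. A bar denotes the reduction of a point.

\subsection{Orbital integrals}

A \emph{weight} on $X$ is a finite collection of triples $(H_i,m_i,\eta_i)$. Here $H_i$ is a $G$-stable effective divisor on $X$ disjoint from $X_0$, $m_i$ is an integer, and $\eta_i$ is a character of finite order of $\pi_1(B)$. For $x\in X(\OO)$ over $a\in B(\OO)^\circ$ put
$$w(x)=\prod_i\big(q^{m_i}\eta_i(\mathrm{Frob}_{\bar a})\big)^{(x\cdot H_i)},$$
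where $(x\cdot H_i)$ is the intersection multiplicity.

Let $\kappa$ be a Galois-invariant character of finite order of the cocharacter lattice of $T_a$. By Tate--Nakayama duality it gives a character of $H^1(F,T_a)$. Whenever $\kappa\ne1$ we assume given a section $e$ of the gerbe $\XX_0\to B_0$, which plays the role of the Kostant section. We then let $\kappa(x)$ be the value of $\kappa$ on the torsor $\mathrm{Isom}(e(a),x)$. For $\kappa=1$ no section is needed. We define
\begin{equation}\label{orb}
I^\kappa_X(a)=\sum_{x\in G(\OO)\backslash X_a(\OO)}\frac{\kappa(x)\,w(x)}{\vol(G(\OO)_x)} .
\end{equation}
The Haar measure on $T_a(F)$ is the one giving volume $1$ to the integral points of the connected N\'eron model. Thus \eqref{orb} is the usual $\kappa$-orbital integral of the function $w\cdot 1_{X(\OO)}$, with $\vol G(\OO)=1$.

Let $\omega_G$ and $\omega_T$ be invariant volume forms on $G$ and $T$ (shrink $B_0$ so that $\omega_T$ exists). Let $v_T(a)$ be the $|\omega_T|$-volume of the integral points of the connected N\'eron model. Then
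\begin{equation}\label{fib}
I^\kappa_X(a)=\frac{v_T(a)}{\vol(G(\OO),|\omega_G|)}\int_{X_a(\OO)}\kappa(x)w(x)\,|\omega_G/\omega_T| .
\end{equation}
This is a fibre integral for a proper submersion, so it is locally constant in $a$. In particular the choice of $\Delta$ does not matter in what follows.

\subsection{The main theorem}

We fix the following data:
\begin{itemize}
\item toral varieties $X$ and $X'$, with groups $G,G'$ and tori $T,T'$, each equipped with a weight;
\item a finite surjective morphism $\nu:B'\to B$ of their quotients;
\item an isogeny $\nu^*T\to T'$ over the generic point of $B'$;
\item a Galois-invariant character $\kappa$ of finite order of the cocharacter lattice of $T$ over $\Q(B')$.
\end{itemize}
We choose $\Delta$ so that $\Delta\circ\nu$ is suitable for $X'$ and $\nu$ is \'etale over $B_0$. We choose $\widetilde B_0$ so that $B_0'=\widetilde B_0/\Ga'$ for a subgroup $\Ga'\subset\Ga$. Then $\kappa$ is a character of $\La$, and its stabilizer $\Ga_\kappa$ contains $\Ga'$.

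Let $B_\kappa$ be the normalization of $B$ in $\widetilde B_0/\Ga_\kappa$. The integral $I_X^\kappa(b)$ is defined for $b\in B_\kappa(\OO)^\circ$, and so, through $B'\to B_\kappa$, for points of $B'(\OO)^\circ$.

\begin{thm}\label{main}
Assume that $\kappa^2=1$ or that $\La^{\Ga'}=0$. Let $Z\subset B$ be thin for $X$, with $\nu^{-1}(Z)$ thin for $X'$. Suppose that the following conditions hold over all local fields of large positive characteristic.
\begin{enumerate}
\item[(a)] $I^\kappa_X(a')=I^1_{X'}(a')$ for every $a'\in B'(\OO)^\circ$ whose reduction does not lie over $Z$.
\item[(b)] $I_X^\kappa(b)=0$ for every $b\in B_\kappa(\OO)^\circ$ whose reduction does not lie over $Z$ and for which the \'etale $F$-scheme $B'\times_{B_\kappa,b}\Spec F$ is ramified.
\end{enumerate}
Then over every nonarchimedean local field of large residue characteristic
$$I^\kappa_X(a')=I^1_{X'}(a')\qquad\text{for all }a'\in B'(\OO)^\circ .$$
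\end{thm}

The proof is given in \ref{proofsec}.

\medskip\noindent
{\bf Remarks.} 1. Condition (b) is empty if $B'=B_\kappa$. In ordinary endoscopy it is needed when the centralizer of $\kappa$ in the dual group is disconnected. The condition $\La^{\Ga'}=0$ holds for elliptic endoscopic data of semisimple groups.

2. By Lang's theorem, \eqref{orb} depends only on the stack $\XX$. So we may replace $(G,X)$ by $(\GL_n,\GL_n\times^GX)$. In this way the theorem covers disconnected groups and groups over number fields. It also covers groups depending on parameters, such as the unitary groups of $F(\sqrt\epsilon)$ for a unit $\epsilon$. The parameters become coordinates on $B$.

3. In the Jacquet--Rallis case, $B$ parametrizes pairs of polynomials, and one takes for $Z$ the locus where their greatest common divisor has degree at least $2$. Condition (a) then says that $\sum_{i=0}^d(-1)^i$ equals $1$ for even $d$ and $0$ for odd $d$.

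4. Thinness cannot be weakened to codimension two. Let $\Gm$ act on $X=\mathbb A^3$ with weights $(1,1,-1)$, and let $X'=B=\mathbb A^2$ with $G'=1$. Then $I^1_X(a)=1+\min(\val a_1,\val a_2)$ and $I^1_{X'}(a)=1$. These agree exactly when $\bar a\neq0$. The orbits over the origin depend on $r-1$ parameters.

\subsection{Change of characteristic}\label{transfer}

We use the transfer principle of Cluckers and Loeser, in the following form (see \cite[\S2.7]{CHL} and \cite{CGH}). Convergent parametrized integrals of constructible functions in the Denef--Pas language are constructible. Moreover, in large residue characteristic, whether a constructible function vanishes identically depends only on the residue field of $F$.

\begin{lem}\label{charp}
It suffices to prove Theorem \ref{main} for the fields $F=k((t))$.
\end{lem}

\begin{proof}
The isogeny $\nu^*T\to T'$ has degree prime to $p$. It therefore induces an \'etale map of connected N\'eron models and an isogeny of their special fibres. So for compatible volume forms $v_T=v_{T'}$, and these factors can be dropped from \eqref{fib}. It remains to deal with the roots of unity in the integrands.

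If $\kappa$ has order $n$, it defines a homomorphism $T[n]\to\mu_n$ over $B_0'$. Then $\kappa(x)$ is given by the local invariant of the image of $\mathrm{Isom}(e(a),x)$ under $H^1(T)\to H^2(T[n])\to H^2(\mu_n)$. This image is the value at $x$ of a single Brauer class on the affine scheme $X_0\times_BB'$. By Gabber's theorem \cite{Ga} the class is represented by an Azumaya algebra. Likewise $\eta_i(\mathrm{Frob}_{\bar a})$ is given by the invariant of a cyclic algebra.

Take as extra parameters a uniformizer, an unramified extension of a fixed sufficiently divisible degree, and a generator of its Galois group. The invariant of a central simple algebra is read off from an isomorphism with a standard cyclic algebra, so it is definable in terms of these parameters. Changing the generator raises all our roots of unity to the same invertible power. The integrals over their level sets are rational, so this replaces the identity by an equivalent Galois conjugate. Thus the identity amounts to finitely many $\Z$-linear relations between constructible functions, and the transfer principle applies.
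\end{proof}

From now on we may assume that $\La^{\Ga'}=0$. Indeed, if $\kappa^2=1$, we multiply $\Ga$ and $\Ga'$ by $\{\pm1\}$, acting on the lattices by scalars, and replace $\widetilde B_0$ by the induced torsor. This does not change $T$, $T'$ or $B_\kappa$.

\section{Global methods}\label{glob}

\subsection{Families}

Let $c$ be as in Proposition \ref{arcs}, for both $X$ and $X'$.

\medskip\noindent
{\bf Definition}. A \emph{family} for $X$ over $k$ consists of:
\begin{itemize}
\item a smooth projective geometrically connected curve $C$, distinct points $o,\infty\in C(k)$, a local parameter $t$ at $o$, and a finite set $\Sigma\subset C\setminus\{o,\infty\}$;
\item a smooth connected affine $k$-scheme $S$ with a point $s_0\in S(k)$;
\item a relative effective divisor $D\subset C_S$, disjoint from $\Sigma_S\cup\infty_S$, with $D_{s_0}=d\cdot o$ and $d\ge1$;
\item an \'etale map $N\to C_S\setminus(\Sigma_S\cup\infty_S)$ which is an isomorphism over $D$, and a morphism $a:N\to B$ such that $D$ is the divisor of $\Delta\circ a$;
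\item a $\Ga$-torsor $\EE$ over $C_S\setminus(D\cup\Sigma_S)$, identified with $a^*\widetilde B_0$ over $N\setminus D$, with a marked section along $\infty_S$.
\end{itemize}
For a geometric point $s$ of $S$, let $\Ga_s$ be the stabilizer of the connected component of $\EE_s$ through the marked point. We require:
\begin{enumerate}
\item[(F1)] \'etale locally near $\Sigma_S$, the torsor $\EE$ is pulled back from $C$;
\item[(F2)] $\La^{\Ga_s}=0$ for all $s$;
\item[(F3)] the derivative $T_sS\to H^0(cD_s,a_s^*TB)$ is surjective for all $s$.
\end{enumerate}
The \emph{central arc} is the point of $B(k[[t]])$ defined by $a_{s_0}$ at $o$.
\medskip

Conditions (F2) and (F3) are open, so it is enough to check them at $s_0$. For (F2) this is because the marked components form an open subset of $\EE$ (EGA IV, 15.6.5), so that $\{s:\gamma\in\Ga_s\}$ is open for each $\gamma$.

We shall freely replace $S$ and $N$ by \'etale neighbourhoods of their base points, with the same residue field. In particular we assume that $t$ is an \'etale coordinate on $N/S$ and that $a(N)$ lies in a coordinate chart $B^1$. We also assume that $N\to B\times C$ is smooth, which is possible by (F3), and that the characters $a^*\eta_i$ come from $\Spec k$.

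The next lemma is a case of a theorem of Moret-Bailly \cite{MB}.

\begin{lem}\label{curve}
Given a $\Ga'$-torsor over $k((t))$, there are $C,o,\infty,t$ as above and a geometrically connected $\Ga'$-cover $\widetilde C\to C$ which induces this torsor at $o$ and splits completely at $\infty$.
\end{lem}

\begin{proof}
Embed $\Ga'$ in a symmetric group $\mathfrak S_l$. The torsor gives an \'etale $k((t))$-algebra of degree $l$. By weak approximation and Krasner's lemma, there is a polynomial over $k(t)$ which defines this algebra at $t=0$, splits at $t=\infty$, and has unramified places of every cycle type. Its Galois group meets every conjugacy class, so it is $\mathfrak S_l$. Let $\widetilde C$ be the curve of its splitting field and put $C=\widetilde C/\Ga'$. The given reduction to $\Ga'$ determines the point $o$. The curve $\widetilde C$ is geometrically connected because it has a rational point.
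\end{proof}

\begin{prop}\label{exist}
Let $a_0'\in B'(k[[t]])^\circ$ be polynomial in some \'etale coordinates, with $d=\val\Delta(\nu a_0')\ge1$. There are a family for $X$, a smooth closed subscheme $S'\subset S$ containing $s_0$, and a family for $X'$ over $S'$ with central arc $a_0'$, such that:
\begin{enumerate}
\item[(i)] over $S'$ the two families have the same $C$, $D$ and $N$, we have $a=\nu a'$, and $\EE$ with its extra structure is induced from the $\Ga'$-torsor $\EE'$;
\item[(ii)] if $R$ is a complete discrete valuation ring, $\Spec R\to S$ sends the closed point to $s_0$, and $a$ lifts to a point of $B'(R[[t]])$ reducing to $a_0'$, then $\Spec R$ maps to $S'$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{curve} to the pull-back of $\widetilde B_0\to B_0'$ by $a_0'$. Let $\Sigma$ be the set of branch points other than $o$.

Let $y'$ be the given coordinates on $B'$ and let $y$ be \'etale coordinates on $B$. Along $a_0'$ the differential $d\nu$ is an injective endomorphism of $k[[t]]^r$. Choose a finite-dimensional complement $U\subset k[t]^r$ to its image. Let $U'\subset k[t]^r$ be the space of vectors of degree $<cd$. On the henselization of $C\times U'\times U$ at $(o,0,0)$ define maps $a'$ and $a$ by
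$$y'(a')=y'(a_0')+u'(t),\qquad y(a)=y(\nu a')+u(t).$$
Then (F3) holds at the origin, for $a$ over $U'\times U$ and for $a'$ over $U'$.

We construct $\EE$ by formal patching. Let $\widehat S$ be the spectrum of the completed local ring of $U'\times U$ at the origin. The divisor $D$ of $\Delta\circ a$ is finite and flat over $\widehat S$, so it is a closed subscheme of $C_{\widehat S}$. Let $\widetilde B$ be the normalization of $B$ in $\widetilde B_0$.

Over each Artinian subscheme of $\widehat S$ we have two finite $\Ga$-schemes: $a^*\widetilde B$ on the henselization at $o$, and the constant cover $\widetilde C\times^{\Ga'}\Ga$ away from $o$. On the overlap they are \'etale and have isomorphic reductions, so they glue. By Grothendieck's existence theorem we get a finite $\Ga$-scheme $\overline\EE$ over $C_{\widehat S}$. In the same way, over $\{u=0\}$, the sections of $\overline\EE/\Ga'$ given by $a'$ and by $\widetilde C$ glue and algebraize.

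The scheme $\overline\EE$ with this section is isomorphic to its models over the completed local rings of $C_{\widehat S}$ at closed points. By Artin approximation \cite{Po} this remains true over the henselizations. A rational point of $\widetilde C$ over $\infty$ lifts to the marked section by Hensel's lemma. By Popescu's theorem \cite{Po}, $\widehat S$ is a limit of smooth affine $(U'\times U)$-schemes. So all these finitely presented data descend to a pointed smooth $(U'\times U)$-scheme $S$. Put $S'=\{u=0\}$, and let $\EE'$ be defined by the section of $\overline\EE/\Ga'$. Since $\Ga_{s_0}=\Ga'$, condition (F2) holds. This proves (i).

In (ii), let $b$ be the lift. Then $y(\nu b)-y(\nu a')=u$ in $R[[t]]^r$. Suppose that the pair $(y'(b)-y'(a'),u)$ is nonzero, and let $(\beta,\bar u)$ be its leading term with respect to a uniformizer of $R$. Then $d\nu(\beta)=\bar u$. This contradicts the injectivity of $d\nu$ and the choice of $U$. Hence $u=0$.
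\end{proof}

\subsection{The moduli stack}

Fix a family for $X$. The torsor $\EE$ defines a torus over $C_S\setminus(D\cup\Sigma_S)$, again denoted by $T$. By (F1), $\EE$ extends across $\Sigma_S$ to a tame cover $\overline\EE$ which is smooth over $S$. Take the $\Ga$-invariants in the Weil restriction of $\La\otimes\Gm$ from $\overline\EE$, and let $J$ be their fibrewise identity component. It is a smooth affine group scheme over $C_S\setminus D$. On each fibre $C_s\setminus D_s$ it is the connected N\'eron model of $T_s$ \cite{Ed}.

\begin{lem}\label{gerbe}
After shrinking $S$ and $N$, the gerbe $a^*\XX_0$ on $N\setminus D$ is the pull-back of a $J$-gerbe $\mathcal G$ on $C_S\setminus D$.
\end{lem}

\begin{proof}
If a section $e$ is given, we take the trivial gerbe. In general $H^2(B_0,T)$ is torsion, so the class of $\XX_0$ comes from $H^2(B_0,T[n])$ for some $n$, which we may assume prime to $p$.

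Replace $S$ and $N$ by their henselizations. Let $\mathcal T$ be the extension by zero of $T[n^\infty]$ to $C_S$. It has no cohomology on $N$, so $H^2(N\setminus D,\mathcal T)=H^3_D(C_S,\mathcal T)$ by excision. By proper base change and Poincar\'e duality,
$$H^3(C_S,\mathcal T)=H^1\big(k,\La_{\Ga_{s_0}}\otimes\Z[1/n]/\Z\big).$$
This is zero because $\La_{\Ga_{s_0}}$ is finite. So the class extends to $C_S\setminus D$. We push it forward along $\mathcal T\to J$ and descend to \'etale neighbourhoods.
\end{proof}

Glue $\XX\times_BN$ and $\mathcal G$ to an algebraic stack $\YY\to C_S$. Let $f:\MM\to S$ be its Weil restriction, so that $\MM_s$ is the stack of sections of $\YY_s\to C$. By \cite[Theorem 1.3]{HR}, $\MM$ is algebraic, locally of finite type, and has affine diagonal. A geometric point of $\MM_s$ gives an arc $x_v$ in $X$, up to the action of $G$, at each $v\in D_s$.

Let $\Cr\subset T^*S$ be the union of the kernels of $df^*$ at all points of $\MM(\kb)$. Let $S_Z\subset S$ be the closed subset of those $s$ for which $a_s(D_s)$ meets $Z$.

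\begin{prop}\label{smooth}
The stack $\MM$ is smooth over $k$. The closure of $\Cr$ has dimension at most $\dim S$, and the closure of $\Cr|_{S_Z}$ has dimension less than $\dim S$.
\end{prop}

\begin{proof}
Since $S$ is affine, $\MM$ is also the stack of sections of the smooth morphism $\YY\to C$. Take a section lying over $s$. The pull-back of the relative tangent complex has cohomology sheaves $\mathcal H^{-1}$ and $\mathcal H^0$. Obstructions to deforming the section lie in $H^1(C,\mathcal H^0)$, and the tangent space of $\MM$ surjects onto $H^0(C,\mathcal H^0)$.

The map $\mathcal H^0\to T_sS\otimes\OO_C$ is an isomorphism outside $D_s$, and its cokernel is $Q=\bigoplus_vQ_{x_v}$. Its kernel is torsion, so we get an exact sequence
$$H^0(C,\mathcal H^0)\to T_sS\to Q\to H^1(C,\mathcal H^0)\to T_sS\otimes H^1(C,\OO_C).$$
By (F3) the map $T_sS\to Q$ is onto, so the last arrow is injective. It sends an obstruction to the obstruction to deforming a constant map $C\to S$, which is zero. Thus $\MM$ is smooth, and $\ker df^*=\bigoplus_vQ_{x_v}^*$.

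Fix a partition $d=d_1+\dots+d_j$. Tuples $(s,v_1,\dots,v_j)$ of distinct points $v_i\in N_s$ form a smooth variety of dimension $\dim S+j$. Expanding $a_s$ in the parameters $t-t(v_i)$ maps it to $\prod_i\mathrm{Jet}_{cd_i}B^1$. By (F3) this map is smooth at the points where $D_s=\sum d_iv_i$. Pull back $\prod_i\mathcal P_{d_i}$ to the locus where it is smooth. By Proposition \ref{arcs} the result has dimension at most $\dim S+j-j$, and the inequality is strict on the part where some $a_s(v_i)$ lies in $Z$. The residue pairing maps this variety to $T^*S$, and the images for all partitions cover $\Cr$.
\end{proof}

For a closed point $s\in S$, extend $J_s$ to the connected N\'eron model over the whole curve. Let $P_s$ be the group scheme of isomorphism classes of $J_s$-torsors. At a geometric point $v$ with inertia group $I_v$, the Kottwitz homomorphism \cite[\S7]{K2} identifies $T_s(\kb((t_v)))/J_s(\kb[[t_v]])$ with $\La_{I_v}$. The following lemma is known (compare \cite[\S4.10]{N1}).

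\begin{lem}\label{prym}
The sum of the Kottwitz homomorphisms induces an isomorphism of the group of geometric components of $P_s$ with the finite group $\La_{\Ga_s}$. The identity component $P_s^0$ is an abelian variety.
\end{lem}

\begin{proof}
Work over $\kb$, and let $C_1\to C$ be the connected $\Ga_s$-cover. The Kottwitz homomorphism sends the norm of $\lambda(\text{uniformizer})$ to the class of $\lambda$. Norms are surjective, locally and globally, and principal divisors on $C_1$ have degree zero. Hence the sum defines a map $\deg:P_s(\kb)\to\La_{\Ga_s}$, and the norm $\mathrm{Pic}(C_1)\otimes\La\to P_s$ is surjective and compatible with degrees. The norm is also $\Ga_s$-invariant. Therefore $\deg$ is onto and its kernel is the image of $\mathrm{Pic}^0(C_1)\otimes\La$.
\end{proof}

\begin{prop}\label{proper}
After shrinking $S$, the stack $\MM$ is a Deligne--Mumford stack, proper over $S$.
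\end{prop}

\begin{proof}
STEP 1. We check the valuative criteria. Let $R$ be a complete discrete valuation ring over $S$ with algebraically closed residue field.

Sections of $\YY$ over the complement of finitely many closed points of the regular surface $C_R$ extend uniquely to $C_R$, and so do their isomorphisms. This can be checked \'etale locally. Near $D$ it holds because $G$-torsors extend \cite[Th\'eor\`eme 6.13]{CS} and $X$ is affine. Elsewhere we must extend $J$-torsors. Such a torsor is an equivariant $\La\otimes\Gm$-torsor on the regular surface $\overline\EE_R$, with trivial action of inertia on the fibres over $\Sigma_R$, together with a section of a finite \'etale cover of $\Sigma_R$. All these data extend.

It remains to work at the generic point of the special fibre of $C_R$. Let $A$ be the henselian local ring there and $K_A$ its fraction field. Over $A$, the stack $\YY$ is a gerbe banded by the torus $T$. It has a section, unique up to isomorphism, because this is true over the residue field. For the same reason the valuation embeds $H^1(K_A,T)$ in $H^1(\Ga_s,\La)$, where $s$ is the closed point. So every $T$-torsor over $K_A$ becomes trivial after an extension of $R$ with ramification index $|\Ga|$. This gives the existence part of the criterion. By (F2) we have $T(K_A)=T(A)$, which gives the uniqueness part.

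Thus $\MM$ is separated. An infinitesimal automorphism of a point of $\MM_s$ is an equivariant map $\EE_s\to\La\otimes\kb$. It has no poles over $\Sigma$. It has none over $D_s$ either, since its eigenvalues in a faithful representation of $G$ are integral there. So it is locally constant, and it vanishes by (F2). Hence $\MM$ is Deligne--Mumford.

STEP 2. We show that $\MM_{s_0}$ is quasi-compact. Fix a $\kb$-point of it, if there is one, with arc $x$ at $o$, and put $L=\kb((t))$. We claim that
$$\{g\in G(L):g^{-1}x\in X(\kb[[t]])\}$$
is bounded modulo $T(L)$.

The orbit of $x$ is closed, so the image of this set in $(T\backslash G)(L)$ is bounded. Over a finite Galois extension $L'$ splitting $T$, the map $G\to T\backslash G$ has Zariski local sections. Hence $g=\tau h$ with $\tau\in T(L')$ and $h$ bounded. Then $\tau^{-1}\gamma(\tau)=h\gamma(h)^{-1}$ is bounded for $\gamma\in\mathrm{Gal}(L'/L)$. So the valuation of $\tau$ lies at bounded distance from the Galois invariants in $\La$. The valuations of the elements of $T(L)$ have finite index in these invariants, and the claim follows.

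Choose a reduced subscheme $\Omega$ of finite type of the affine Grassmannian which consists of such elements $g$ and meets all their $T(L)$-orbits. Let $J'\to J_{s_0}$ be the dilatation defining a congruence subgroup at $o$. If its level is high enough, the homomorphisms $\tau\mapsto g^{-1}\tau g$ extend to $J'\to G$ over $\Omega$. We can then modify our point by $g\in\Omega$ and twist it by a $J'$-torsor. Any two sections of $\YY_{s_0}$ over $\kb$ are generically isomorphic, so the resulting morphism $\mathrm{Bun}_{J'}\times\Omega\to\MM_{s_0}$ is surjective on $\kb$-points. Its source is of finite type by Lemma \ref{prym}.

STEP 3. Let $W$ be the image in $S$ of a connected component of $\MM$. It is irreducible, and it is closed by Step 1. The conormal bundle of its smooth locus lies in $\Cr$ and has dimension $\dim S$. By Proposition \ref{smooth} only finitely many $W$ can occur. Removing those that miss $s_0$, we may assume that every component of $\MM$ meets $\MM_{s_0}$.

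Let $\mathcal U$ be a quasi-compact open substack containing $\MM_{s_0}$. By Step 1, every point of $\MM$ over the local ring of $s_0$ specializes into $\MM_{s_0}$. So over this ring $\mathcal U$ equals $\MM$ and is proper. After shrinking $S$, the stack $\mathcal U$ is proper over $S$, hence closed in $\MM$. It meets every component, so $\mathcal U=\MM$.
\end{proof}

\subsection{The support theorem}

By Propositions \ref{smooth} and \ref{proper} and Deligne's theorem, the complex $Rf_*\Ql$ is pure. Over $\kb$ it is therefore a direct sum of shifted simple perverse sheaves \cite[5.3.8, 5.4.5]{BBD}.

\begin{thm}\label{support}
None of these simple perverse sheaves is supported in $S_Z$.
\end{thm}

\begin{proof}
We argue as in \cite{MS}. Suppose that a summand has support $W\subset S_Z$, of dimension $j$. Let $s$ be a general point of $W$. By Proposition \ref{smooth} the cone $\Cr_s$ has dimension at most $\dim S-j-1$. So a general $(j+1)$-dimensional subspace of $T_s^*S$ meets it only in $0$. Choose functions $g_0,\dots,g_j$ vanishing at $s$ whose differentials span such a subspace, with $g_1,\dots,g_j$ local coordinates on $W$. Then $(g_0,\dots,g_j)\circ f$ is smooth along $\MM_s$.

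Let $S_1=\{g_1=\dots=g_j=0\}$. The function $g_0$ on $f^{-1}(S_1)$ is smooth along $\MM_s$. By proper base change, the vanishing cycles of $Rf_*\Ql|_{S_1}$ with respect to $g_0$ are zero at $s$. But near $s$ our summand restricts to a nonzero complex on $S_1$ supported at $s$, and its vanishing cycles are nonzero. This is a contradiction.
\end{proof}

\begin{cor}\label{extend}
Let $\mathcal K$ be a $\Z$-linear combination of perverse sheaves on $S$, none of whose simple constituents is supported in $S_Z$. If its traces of Frobenius vanish on $(S\setminus S_Z)(k')$ for all finite extensions $k'/k$, then its trace at $s_0$ is zero.
\end{cor}

\begin{proof}
A class in the Grothendieck group is determined by its trace functions \cite[1.1.2]{La}, so $\mathcal K$ restricts to zero on $S\setminus S_Z$. Distinct simple constituents remain simple and distinct on this open set. Hence $\mathcal K=0$ in the Grothendieck group.
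\end{proof}

\subsection{Stabilization}

For each divisor $H_i$ in the weight, $\sum_{v\in D_s}(x_v\cdot H_i)$ is the degree of a relative effective divisor. It is therefore a locally constant function $n_i$ on $\MM$. Let $\mathcal L$ be the geometrically constant sheaf of rank one on $\MM$ on which the Frobenius of $k$ acts by $\prod_i(|k|^{m_i}\eta_i(\mathrm{Frob}))^{n_i}$. Its trace function is $\prod_{v\in D_s}w(x_v)$.

The marked section splits $T$ along $\infty_S$. So each $\lambda\in\La$ defines a $J$-torsor $\OO(\lambda\cdot\infty)$, trivialized away from $\infty_S$. Twisting by these torsors gives an action of $\La$ on $(\MM,\mathcal L)$ over $S$, defined over $k$. For a character $\chi$ of $\La$, let $\mathcal K_\chi$ be the alternating sum of the generalized $\chi^{-1}$-eigenspaces in the perverse cohomology of $Rf_*\mathcal L$. By Theorem \ref{support}, these eigenspaces have no constituents supported in $S_Z$.

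The next formula is a version of the stabilization of Kottwitz \cite{K1} and of the point count in \cite[\S8]{N1}. If $\chi$ is fixed by $\Ga_s$, the marked component of $\EE_s$ makes it a Galois-invariant character of the cocharacter lattice of $T_s$ at every place.

\begin{prop}\label{stab}
Assume that $\chi=1$ or that a section $e$ is given. Let $s\in S(k')$. The trace of Frobenius on $\mathcal K_\chi$ at $s$ is zero unless $\Ga_s$ fixes $\chi$. In that case it equals
$$\#P_s^0(k')\prod_{v\in D_s}I_X^\chi(a_{s,v}),$$
where $v$ runs over closed points and $a_{s,v}$ is the arc of $a_s$ at $v$.
\end{prop}

\begin{proof}
To simplify the notation take $k'=k$. Let $K=k(C)$ and $\overline K=\kb(C)$, and let $\mathbb A$ be the adeles of $K$. For a place $v$ of $K$ put $\breve\OO_v=\OO_v\hat\otimes_k\kb$ and $\breve K_v=K_v\hat\otimes_k\kb$. Let $\mathbb J=\prod_vJ_s(\breve\OO_v)$, and let $\mathbb T\supset\mathbb J$ be the restricted product of the groups $T(\breve K_v)$. We give $\mathbb J^\sigma$ volume $1$.

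Since $P_s(k)$ is finite, each $\lambda\in\La$ has finite order on the reduced coarse space of $\MM_s$. So $\lambda\sigma$ is the Frobenius of another $k$-form of this space. By the trace formula, its trace on cohomology is the number $N(\lambda)$ of its fixed points, counted with their weights. As automorphism groups are finite, $N(\lambda)$ is also the weighted mass of the groupoid of fixed points.

Choose a section $e$ of $\YY_s$ over $\overline K$ and an isomorphism $\sigma e\simeq e$, taking the given section if there is one. Let $\mathbb X_v$ be the set of classes of sections over $\breve\OO_v$ equipped with a generic isomorphism to $e$. Let $\mathbb X$ be the restricted product of these sets. Then $\MM_s(\kb)$ is the quotient groupoid $T(\overline K)\backslash\mathbb X$, and $\lambda$ acts through the element $\lambda(t_\infty)\in\mathbb T$.

Let $\beta\in T(\breve K_v)$. By Lang's theorem for $G(\breve\OO_v)$ or $J_s(\breve\OO_v)$, the groupoid $T(K_v)\backslash\mathbb X_v^{\beta\sigma}$ is the groupoid of sections over $\OO_v$ whose generic class relative to $e$ is the class of $\beta$ in $T(\breve K_v)_\sigma$. Let $\mu_v(\beta)$ be the sum of $w/\vol(\mathrm{Aut})$ over this groupoid. Sorting the fixed points by their class in $T(\overline K)_\sigma$, we get
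$$N(\lambda)=\vol\big(T(K)\backslash T(\mathbb A)\big)\sum_{b\in T(\overline K)_\sigma}\ \prod_v\mu_v\big((b\lambda)_v\big).$$

Put $\mathbb I=\mathbb T/T(\overline K)$. The snake lemma gives an exact sequence
$$0\to T(K)\backslash T(\mathbb A)\to\mathbb I^\sigma\to T(\overline K)_\sigma\to\bigoplus_vT(\breve K_v)_\sigma\to\mathbb I_\sigma\to0 .$$
The group $\mathbb I$ is an extension of $P_s(\kb)$ by the quotient of $\mathbb J$ by a finite subgroup. The marked component of $\EE_s$ is defined over $k$, so $\sigma$ acts trivially on $\La_{\Ga_s}$. Lemma \ref{prym} and Lang's theorem now give
$$\mathbb I_\sigma=\La_{\Ga_s},\qquad\vol(\mathbb I^\sigma)=\#P_s(k)=|\La_{\Ga_s}|\cdot\#P^0_s(k).$$
Thus $N(\lambda)$ is $\vol(\mathbb I^\sigma)$ times the sum of $\prod_v\mu_v(\beta_v)$ over the collections $(\beta_v)$ with image $\lambda$ in $\La_{\Ga_s}$. By Fourier inversion on this finite group,
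$$N(\lambda)=\#P_s^0(k)\sum_\chi\chi(\lambda)^{-1}\prod_v\sum_{\beta\in T(\breve K_v)_\sigma}\chi(\beta)\mu_v(\beta).$$

The Kottwitz isomorphism of $T(\breve K_v)_\sigma$ with the Galois coinvariants of $\La$ extends the Tate--Nakayama isomorphism \cite{K2}; we normalize signs so that the class $\beta$ is the class of $\mathrm{Isom}(e,x)$. So for $v\in D_s$ the inner sum is $I^\chi_X(a_{s,v})$. For $v\notin D_s$ there is one section over $\OO_v$, with automorphism group $J_s(\OO_v)$. Its class is zero if $e$ is the given section. Under our assumption the inner sum is therefore $1$.

On the other hand $\lambda$ commutes with Frobenius, so $N(\lambda)$ is the sum over $\chi$ of $\chi(\lambda)^{-1}$ times the trace on $\mathcal K_\chi$. We conclude by linear independence of characters.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofsec}

By Lemma \ref{charp} we take $F=k((t))$. Let $a_0'\in B'(\OO)^\circ$. By local constancy we may assume that it is polynomial in \'etale coordinates. By (a) we may assume that $\val\Delta(\nu a_0')\ge1$.

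Take the two families of Proposition \ref{exist}. Let $\mathcal K_\kappa$ be attached to $X$ over $S$. Let $\mathcal K'_1$ be attached to $X'$ over $S'$, and extend it by zero to $S$. We have $S'_{\nu^{-1}(Z)}=S'\cap S_Z$. So by Theorem \ref{support} neither has a constituent supported in $S_Z$.

\medskip\noindent
STEP 1. We show that, after shrinking $S$, the traces of $\mathcal K_\kappa$ vanish outside $S'\cup S_Z$.

If $\Ga_s\subset\Ga_\kappa$, the marked component of $\EE_s$ generates a $\Ga_\kappa$-subtorsor $\EE_{\kappa,s}$. It lifts each arc $a_{s,v}$ to $B_\kappa$. Let $\Xi\subset S$ be the constructible set of points $s$ such that $\Ga_s\subset\Ga_\kappa$ and the tame cover $\EE_{\kappa,s}/\Ga'$ is unramified along $D_s$. By Proposition \ref{stab} and (b), the traces of $\mathcal K_\kappa$ vanish outside $\Xi\cup S_Z$. So it is enough to show that every irreducible component $W$ of the closure of $\Xi$ which contains $s_0$ lies in $S'$.

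Choose a complete discrete valuation ring $R$ with algebraically closed residue field, and a map $\Spec R\to W$ sending the generic point to the generic point and the closed point to $s_0$. By normality, the subtorsor $\EE_\kappa$ extends from the generic fibre to $C_R\setminus(D\cup\Sigma_R)$. On the special fibre it passes through the marked point, so it contains $\EE'_{s_0}$.

The cover $\EE_\kappa/\Ga'$ is unramified at the generic points of $D$. By purity of the branch locus it is trivial over $\Spec R[[t]]\setminus D$. Hence its section $a_0'$ on the special fibre extends, and lifts $a$ to $B'$ outside $D$. Since $\nu$ is finite, the lift extends to $\Spec R[[t]]$. By Proposition \ref{exist}(ii) we get $W\subset S'$.

\medskip\noindent
STEP 2. Let $s\in S'(k')$. The tori $T_s$ and $T'_s$ are related by an isogeny of degree prime to $p$. So the corresponding abelian varieties are isogenous and have the same number of points. By Proposition \ref{stab}, the trace of $\mathcal K_\kappa-\mathcal K_1'$ at $s$ is
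\begin{equation}\label{diff}
\#P_s^0(k')\Big(\prod_{v\in D_s}I_X^\kappa(a'_{s,v})-\prod_{v\in D_s}I^1_{X'}(a'_{s,v})\Big).
\end{equation}
By (a) this is zero for $s\notin S_Z$. Together with Step 1, this shows that the traces of $\mathcal K_\kappa-\mathcal K'_1$ vanish on $S\setminus S_Z$. By Corollary \ref{extend}, the expression \eqref{diff} vanishes at $s_0$. There $D_{s_0}$ is supported at the single point $o$, and we obtain $I^\kappa_X(a_0')=I^1_{X'}(a_0')$. \qed

\section{A fundamental lemma for orthogonal groups}\label{orthsec}

\subsection{Statement}

Let $V$ be a nondegenerate quadratic space of dimension $n\ge3$ over $F$. Let $A\in\mathfrak{so}(V)$, and let $u\in V$ be a cyclic vector for $A$. Put
$$P(z)=\det(z-A),\qquad P_1(z)=P(z)\cdot\big((z-A)^{-1}u,u\big).$$
These polynomials are coprime. One of them has the form $\Phi(z^2)$ and the other the form $z\Psi(z^2)$. We assume that their coefficients are integral, since otherwise the sets below are empty. Let $\rho$ be the length of $\OO[y]/(\Phi,\Psi)$ over $\OO$, that is, the valuation of the resultant of $\Phi$ and $\Psi$.

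Let $E=F(\sqrt\epsilon)$, where $\epsilon$ is a nonsquare unit, and put
$$A'=\sqrt\epsilon A,\qquad V'=F[A']u\subset V_E .$$
Then $V'$ is another $F$-form of the quadratic space $V_E$, and $A'\in\mathfrak{so}(V')$. Let $\mathcal N$ be the set of self-dual lattices in $V$ which contain $u$ and are stable under $A$. Define $\mathcal N'$ in the same way for $(V',A')$. We regard the elements of both sets as lattices in $V_E$. For two self-dual lattices, let $\delta(L_1,L_2)$ be the length of $L_1/(L_1\cap L_2)$.

\begin{thm}\label{orth}
Suppose that the residue characteristic of $F$ is large with respect to $n$. Let $L_0\subset V_E$ be a self-dual lattice. If $\rho$ is even, then
$$\sum_{L\in\mathcal N}(-1)^{\delta(L,L_0)}=(-1)^{\rho/2}\sum_{L\in\mathcal N'}(-1)^{\delta(L,L_0)} .$$
If $\rho$ is odd, both sums are zero.
\end{thm}

The two sums are orbital integrals for the action of $\SO_n$ on $\mathfrak{so}_{n+1}$, twisted by the unramified quadratic character of the spinor norm. When $P(z)=\pm P_2(z)P_2(-z)$ with factors coprime modulo the maximal ideal, the theorem is the Jacquet--Rallis identity. The general case is suggested by quadratic base change for orthogonal Gross--Prasad periods, in the spirit of Getz and Wambach \cite{GW}; we do not pursue this here. A fundamental lemma for a different comparison involving these periods was proved by Mao and Wan \cite{MW}.

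The sign $(-1)^\delta$ is not a weight in the sense of Section \ref{loc}. So we deduce the theorem directly from Theorem \ref{support}.

\subsection{Invariants and the locus of codimension two}

Let $\XX=[(\mathfrak{so}_n\times\mathbb A^n)/\mathrm O_n]$, presented as a quotient by $\GL_n$. By the first fundamental theorem for $\mathrm O_n$, the invariants are generated by the $n$ free coefficients of $P$ and $P_1$. A coprime pair comes from a triple $(V,A,u)$ which is unique up to a unique isomorphism. Namely $V=F[z]/P$, $A=z$, $u=1$, and $(g,h)$ is the sum of the finite residues of $g(z)h(-z)P_1(z)P(z)^{-1}dz$. So we have a toral variety with $B=\mathbb A^n$ and $T=1$, and we take for $\Delta$ the resultant of $P$ and $P_1$.

Let $Z\subset B$ be the locus where $\gcd(P,P_1)$ has degree at least $3$ or is divisible by $z^2$. It is closed of codimension two. Outside $Z$ the gcd is $1$, $z$, or $z^2-\alpha^2$ with $\alpha\ne0$.

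\begin{lem}
The subset $Z$ is thin.
\end{lem}

\begin{proof}
Consider the variety of triples $(A,u,\xi)$ with $\xi\in\mathfrak{so}_n$, $[\xi,A]=0$ and $\xi u=0$. Thinness means that its part over $Z$ has dimension at most $\dim\mathfrak{so}_n+n-2$.

The group $\SO_n$ has no characters. So an $\SO_n$-stable prime divisor in $\mathfrak{so}_n\times\mathbb A^n$ is defined by an $\SO_n$-invariant, and it maps onto a divisor in $B$. This gives the bound for $\xi=0$.

The orbits of elements $\xi$ of rank $2j$ depend on at most $j$ parameters. So the corresponding triples form a set of dimension at most $\dim\mathfrak{so}_n+j+(n-2j)$. This suffices for $j\ge2$. For nilpotent $\xi$ of rank $2$ there are no parameters, and the bound holds again.

In the remaining case $\xi$ is semisimple of rank $2$. Then $V=V_2\oplus V_{n-2}$, the operator $A$ preserves this decomposition, and $u\in V_{n-2}$. Up to the action of $\mathrm O_n$ these triples form an irreducible family. Its general member has gcd equal to $z^2-\alpha^2$ with $\alpha\neq 0$. So the part over $Z$ has dimension less than $\dim\mathfrak{so}_n+n-1$.
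\end{proof}

Let $\theta$ be the isometry $g(z)\mapsto g(-z)$ of $V$. It fixes $u$ and anticommutes with $A$. It is induced by the involution $(A,u)\mapsto(-A,u)$ of $\XX$ over $B$.

\begin{lem}\label{chain}
Let $a\in B(\kb[[t]])$ satisfy $\Delta(a)\ne0$ and $a(0)\notin Z$. Then the set of self-dual $A$-stable lattices containing $u$ is either empty or a chain $L^{(0)},\dots,L^{(\rho)}$ with $\delta(L^{(i)},L^{(j)})=|i-j|$ and $\theta L^{(i)}=L^{(\rho-i)}$.
\end{lem}

\begin{proof}
Put $\OO=\kb[[t]]$. The dual of the lattice $\OO[A]u$ is $P_1(A)^{-1}\OO[A]u$. So our lattices correspond to the Lagrangian submodules of the quotient $M\simeq\OO[z]/(P,P_1)$.

If the gcd at $a(0)$ is $1$ or $z$, then $\rho=0$ and $M$ is cyclic over $\OO$. So there is at most one Lagrangian. Otherwise $M=M_\alpha\oplus M_{-\alpha}$. The two summands are isotropic, dual to each other, cyclic over $\OO$ of length $\rho$, and exchanged by $\theta$. The Lagrangian submodules then correspond to the submodules of $M_\alpha$.
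\end{proof}

\subsection{Proof of Theorem \ref{orth}}

Both sums are integrals over $\GL_n(F)$ of functions definable in terms of the data. By the transfer principle of \ref{transfer} we may take $F=k((t))$.

Recall that the maximal isotropic subspaces of an even-dimensional quadratic space form two families, distinguished by the parity of the codimension of their intersections (see \cite{Mu}). Applying this to $t^{-j}L_0/t^jL_0$ for large $j$, we see that $\delta$ is additive modulo $2$. So the choice of $L_0$ does not matter. We may assume that $\mathcal N\cup\mathcal N'$ is nonempty and contains $L_0$. The statement then depends only on a finite jet of $(P,P_1)$, so we may assume that this arc is polynomial.

Take a family with this central arc, by Proposition \ref{exist} with $X'=X$. As $T=1$, the set $\MM_s(\kb)$ is the product over the geometric points $v\in D_s$ of the sets of lattices at $v$. The involution $\theta$ acts on $\MM$ over $S$. The sets $\mathcal N$ and $\mathcal N'$ are the fixed points of $\sigma$ and of $\theta\sigma$ on $\MM_{s_0}(\kb)$. Write $\rho_v$ for the invariant $\rho$ at $v$. Then $\sum_v\rho_v=\rho$ for all $s$, this being the degree of a relative divisor.

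Summing $\delta$ over $v$ gives a function $\delta$ on $\MM\times_S\MM$. It is locally constant modulo $2$. Indeed, two points give self-dual bundles $\mathcal V_1,\mathcal V_2$ on $N$, identified outside $D$. For large $j$ they define Lagrangian subbundles of $\mathcal V_1(jD)/\mathcal V_1(-jD)$ for the residue form, and $\delta$ is the codimension of their intersection.

By Theorem \ref{support}, every component of $\MM$ has points over $S\setminus S_Z$. So Lemma \ref{chain} gives
$$\delta(x,\theta x)\equiv\rho\pmod 2\qquad\text{for all }x\in\MM .$$
If $\rho$ is odd, then $\theta$ reverses the signs in both sums, and they vanish.

Let $\rho$ be even. Then the function $\tau=\delta(\cdot,L_0)\bmod2$ on $\MM_{s_0}(\kb)$ is invariant under $\theta$ and $\sigma$. Since $f$ is proper, after shrinking $S$ it extends to a locally constant $\theta$-invariant function on $\MM$ with $\delta(x,x')\equiv\tau(x)+\tau(x')$.

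Let $\MM'$ be the quadratic twist of $\MM$ by $\theta$. Consider the geometrically constant sheaves of rank one on $\MM$ and $\MM'$ on which Frobenius acts by $(-1)^\tau$ and by $(-1)^{\tau+\rho/2}$ respectively. Theorem \ref{support} applies to both direct images. By Corollary \ref{extend} it suffices to compare their traces at the points $s\in(S\setminus S_Z)(k')$.

If $[k':k]$ is even, the traces are obviously equal. Let $[k':k]$ be odd and let $\varphi$ be the Frobenius of $k'$. We must show that
\begin{equation}\label{last}
\sum_{\varphi x=x}(-1)^{\tau(x)}=(-1)^{\rho/2}\sum_{\theta\varphi x=x}(-1)^{\tau(x)},\qquad x\in\MM_s(\kb).
\end{equation}
By Lemma \ref{chain} we may assume that $\MM_s(\kb)=\prod_v\{0,\dots,\rho_v\}$, with $\tau=\sum_vi_v$ up to a constant. Both sums then factor over the cycles of $\varphi$ on the points of $D_s$.

Consider a cycle of length $l$ on which $\rho_v=h$. For a suitable orientation of the chains,
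$$\varphi(i_1,\dots,i_l)=(i_l^*,i_1,\dots,i_{l-1}),$$
where either $i^*=i$ or $i^*=h-i$. The involution $\theta$ replaces every $i$ by $h-i$. Put $e_h=1$ for even $h$ and $e_h=0$ for odd $h$. The sums of $(-1)^{i_1+\dots+i_l}$ over the fixed points are as follows.
$$\begin{array}{ll|cc}
 & & \varphi&\theta\varphi\\ \hline
l\text{ odd},& i^*=i& e_h& (-1)^{\lfloor h/2\rfloor}e_h\\
l\text{ odd},& i^*=h-i& (-1)^{\lfloor h/2\rfloor}e_h& e_h\\
l\text{ even},& i^*=i& h+1& (-1)^{lh/2}(h+1)\\
l\text{ even},& i^*=h-i& e_h& e_h
\end{array}$$
In each row either both entries vanish, or $lh$ is even and their ratio is $(-1)^{lh/2}$. The sum of $lh$ over all cycles is $\rho$. This proves \eqref{last}, and with it the theorem. \qed

\end{document}
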